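# Diffusion in the Planar Lorentz Gas on Ergodic Delone Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Lorentz gas describes a particle moving through an infinite array of fixed scatterers. Its limit of vanishing scatterer size is understood for a large class of arrays. At fixed size, convergence to Brownian motion has been available only for periodic arrays and their local perturbations. We consider small scatterers of fixed radius, centred on an arbitrary stationary ergodic Delone set in the plane. We prove that if the free path length has finite variance, then for almost every configuration the trajectory converges to a nondegenerate Brownian motion. We assume no periodicity, independence, mixing or finite horizon. Without the variance condition, the displacement is at most of order $\sqrt{t\log t}$, the rate attained by lattices. The results hold for hard discs and for a class of radial potentials. The proof represents the deterministic motion exactly in terms of a reversible random walk.

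## 1. Introduction

In the Lorentz gas, a point particle travels with unit speed among scatterers of radius $\rho$, centred at the points of a locally finite set $\mathcal P$. Once $\mathcal P$ is fixed, the only randomness is in the initial condition. The model poses two basic questions. Is the motion governed by a kinetic equation as $\rho\to0$? And does it converge, for fixed $\rho$, to Brownian motion at large times?

Marklof and Strömbergsson [MS] answered the first question for a class of sets that includes lattices, quasicrystals and Poisson configurations. Their memoir ends by asking which configurations are diffusive and which are superdiffusive. It points out that at fixed $\rho$ the answer is known only in the periodic case.

For periodic arrays with bounded free paths (*finite horizon*), the Brownian limit is due to Bunimovich, Sinai and Chernov [BS, BSC]. Dimension three was treated recently by Canestrari, Chen and Liverani [CCL]. For planar periodic arrays with infinite horizon, the variance of the free path diverges logarithmically, and the correct normalisation is $\sqrt{t\log t}$ [Bl, SV, CD]. Local perturbations of periodic arrays are studied in [DSV].

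For aperiodic arrays there are results on recurrence, ergodicity and mixing [Le, LT, CL]. There are also Brownian limits for Poisson scatterers when $\rho$ tends to zero with the time scale [LuT]. To our knowledge, no central limit theorem at fixed $\rho$ has appeared for a genuinely aperiodic Lorentz gas, even with independently placed scatterers; see the survey [DL].

In this paper we prove such a theorem in the plane, for all ergodic Delone sets and small fixed $\rho$, under one condition on the free path. We do not treat higher dimensions or overlapping scatterers, and we do not show that the condition is necessary.

### 1.1. Assumptions on the scatterer configuration

Let $\mathcal P$ be a random subset of $\mathbb R^2$ with the following properties.

- **[D1]** *Ergodicity:* The law of $\mathcal P$ is invariant and ergodic under translations.
- **[D2]** *Delone property:* There are constants $r_0,r_1>0$ such that distinct points of $\mathcal P$ are at least $r_0$ apart, and every disc of radius $r_1$ meets $\mathcal P$.

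Let $\tau$ be the length of the free path that follows a typical collision. Thus the scatterer is chosen according to the Palm measure of $\mathcal P$, and the outgoing direction and impact parameter are uniformly distributed. Our last assumption depends on $\rho$.

- **[D3]** *Finite variance:* $\mathbb E\,\tau^2<\infty$.

Equivalently, a particle started at a generic point in a uniform direction has a finite expected distance to its first collision.

### 1.2. The Lorentz process for hard discs

Let $\mathcal K_\rho$ be the complement of the discs of radius $\rho$ centred on $\mathcal P$. Let $q(t)$ be the position of a particle that is reflected specularly at $\partial\mathcal K_\rho$.

**Theorem 1.1.** *There is $\rho_0=\rho_0(r_0,r_1)>0$ with the following property. Let $\rho\le\rho_0$ and assume* [D1–3]. *Then there is a deterministic positive definite matrix $\Sigma$ such that, for almost every $\mathcal P$ and every absolutely continuous initial distribution on $\mathcal K_\rho\times S^1$, the process*
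$$t\mapsto T^{-1/2}q(Tt)$$
*converges in distribution in $C([0,\infty),\mathbb R^2)$, as $T\to\infty$, to Brownian motion with covariance $\Sigma$.*

Lattices show that [D3] cannot be dropped. The next result says that no configuration is faster than a lattice.

**Theorem 1.2.** *Let $\rho\le\rho_0$ and assume only* [D1–2]. *Let the initial condition have an absolutely continuous distribution given $\mathcal P$. Under the joint law of $\mathcal P$ and the initial condition, the family*
$$(T\log T)^{-1/2}\max_{t\le T}|q(t)-q(0)|,\qquad T\ge2,$$
*is tight.*

### 1.3. The Lorentz process for potentials

A radial scatterer preserves the signed impact parameter $w\in(-1,1)$, measured in units of $\rho$. It turns the velocity through an angle $\psi\in(0,2\pi)$. We assume:

- **[S]** We have $w=\Theta(\psi)$, where $\Theta$ is a $C^2$ bijection from $[0,2\pi]$ to $[-1,1]$ with $\Theta(2\pi-\psi)=-\Theta(\psi)$ and $|\Theta'(\psi)|\asymp\sin(\psi/2)$. The time spent inside a scatterer is $O(\rho)$.

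Hard discs have $\Theta(\psi)=\cos(\psi/2)$. The truncated Coulomb potentials of [MS, §5.4] are also covered. For these,
$$\Theta(\psi)=\frac{A\cos(\psi/2)}{(\sin^2(\psi/2)+A^2\cos^2(\psi/2))^{1/2}}$$
with a constant $A\neq0$.

**Theorem 1.3.** *Theorems 1.1 and 1.2 hold for every scattering law satisfying* [S], *with $\rho_0$ depending also on that law.*

### 1.4. Outline of the paper

Section 2 expresses Liouville measure as a product of factors along the sequence of scatterers visited. We use a contraction argument of the kind familiar from the anti-integrable limit [AA].

Section 3 controls grazing collisions and near misses. The usual tool is a growth lemma for wave fronts [CM, Ch. 5]. For a general $\mathcal P$, however, a whole wave front may be absorbed in tiny pieces by a wall of nearly aligned scatterers. We show instead that each nearly singular event is unlikely *either* given the past *or* given the future.

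Section 4 decomposes the product of Section 2 in a way that respects time reversal. This adapts Kalikow's decomposition of processes with long memory [Ka, CFF]. The result is an exact random walk among symmetric conductances. Section 5 proves the theorems, and Section 6 gives examples and open questions.

## 2. Itineraries and Liouville measure

### 2.1. Collision coordinates

We work throughout under [S], and measure length and time in units of $\rho$. The scatterers are then unit discs whose centres are at least $\Lambda=r_0/\rho$ apart. Every disc of radius $\kappa\Lambda$ contains a centre, where $\kappa=r_1/r_0$. We take $\Lambda$ large and put $\ell=\log\Lambda$.

Constants $C,c>0$ depend only on $\kappa$ and the scattering law. Constants $C_\Lambda,c_\Lambda$ may also depend on $\Lambda$. We extend $\Theta$ by constants to $\mathbb R$, so that $\Theta'$ is Lipschitz and vanishes outside $(0,2\pi)$.

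Put $e(\varphi)=(\cos\varphi,\sin\varphi)$. An oriented line through $x$ with direction $\varphi$ has impact parameter $w=(x-p)\cdot e(\varphi+\pi/2)$ at $p$. Its impact parameter at $p'=p+Le(\alpha)$ is
$$w'=w+L\sin(\varphi-\alpha).\tag{2.1}$$

A collision is a triple $(p,w,\varphi)$, where $\varphi$ is the outgoing direction. Liouville measure $\mu=\sum_p dw\,d\varphi$ is preserved by the collision map and by time reversal. We denote the collisions of an orbit by $(p_i,w_i,\varphi_i)$. *Flight $j$* joins collisions $j$ and $j+1$, and $p_{j+1}-p_j=L_je(\alpha_j)$. We write $h_i=1-|w_i|$, so that $|\Theta'(\psi_i)|\asymp\sqrt{h_i}$.

An *edge* is an ordered pair of distinct centres. An *obstacle* of an edge is a third centre within distance $4$ of the segment joining them. An edge without obstacles is *clear*.

If a line along the edge has impact parameter $w''$ at an obstacle, we call $|w''|-1$ the *clearance* of that obstacle. The line gives a flight precisely when all clearances are positive. Differentiating (2.1) shows that
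$$|dw''|\le2\max(|dw|,|dw'|).\tag{2.2}$$
The *margin* $m_j$ of flight $j$ is the minimum of $h_j$, $h_{j+1}$ and its clearances.

The translation action has at most countably many eigenvalues. We may therefore fix $S\in[3\kappa\Lambda,4\kappa\Lambda]$ such that $S\mathbb Z^2$ acts ergodically. Put $\square_z=S(z+[0,1)^2)$ for $z\in\mathbb Z^2$. Let $\nu$ be the probability measure on pairs ($\mathcal P$, orbit), modulo $S\mathbb Z^2$, given by
$$\int f\,d\nu=\text{const}\cdot\mathbb E\int_{p_0\in\square_0}f\,d\mu.$$
By stationarity, $\nu$ is invariant under the shift of the collision index and under time reversal. Assumption [D3] says that $\int L_0^2\,d\nu<\infty$.

### 2.2. Long flights

For lattices, estimates of the following type go back to [BGW].

**Lemma 2.1.** *Fix a disc of radius $L\ge\Lambda$. Consider the oriented lines containing a segment of length $L/2$ that starts in this disc and meets no scatterer. These lines have measure at most $C_\Lambda$.*

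*Proof.* We may assume that $r=L/20$ is much larger than $S$. Each such line meets $B(x,r/2)$ and avoids all scatterers in $B(x,2r)$, for one of boundedly many points $x$. Fix $x$, choose a centre $p(z)$ in each square $\square_z$, and set
$$u=\sum_{\square_z\subset B(x,r)}\bigl(1_{\square_z}-\pi^{-1}S^2\,1_{B(p(z),1)}\bigr).$$
Each summand has integral zero. It is therefore the divergence of a bounded vector field supported in a slightly larger square. Hence both $\int|\hat u|^2$ and $\int|\hat u(\xi)|^2|\xi|^{-2}d\xi$ are at most $C_\Lambda r^2$. By Cauchy–Schwarz, so is $\int|\hat u(\xi)|^2|\xi|^{-1}d\xi$.

By the Fourier slice theorem, the last integral is a constant multiple of the integral, over all lines, of the squared line integral of $u$. On each line under consideration, the line integral of $u$ is at least $r/2$. ∎

It follows that the flights with $L_0\ge L$ starting in a given disc of radius $2L$ have $\mu$-measure at most $C_\Lambda$. Averaging gives
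$$\nu(L_0\ge L)\le C_\Lambda L^{-2}.\tag{2.3}$$
The lemma and stationarity also show that almost every initial condition has infinitely many collisions in both time directions.

### 2.3. Formal orbits

An *itinerary* on an integer interval $[a,b]$ consists of centres $p_a,\dots,p_b$ and real numbers $\alpha_a,\dots,\alpha_{b-1}$ with $p_{j+1}-p_j=L_je(\alpha_j)\ne0$. We identify itineraries whose angles differ by a common multiple of $2\pi$.

Given boundary values $w_a,w_b\in[-1,1]$, consider the equations
$$w_i=\Theta(\psi_i),\qquad\psi_i=\varphi_i-\varphi_{i-1},\qquad\varphi_j=\alpha_j+\arcsin\frac{w_{j+1}-w_j}{L_j},\tag{2.4}$$
for $a<i<b$ and $a\le j<b$. They form a fixed point problem on $[-1,1]^{b-a-1}$ with Lipschitz constant $C/\Lambda$. We call the unique solution a *formal orbit*.

Let $V_j$ be the indicator that all clearances of its $j$th flight are positive. Up to null sets, true orbit segments correspond bijectively to formal orbits with all $V_j=1$ and all $\psi_i\in(0,2\pi)$.

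Put $\theta_i=\Theta'(\psi_i)$ and $\lambda_j=(L_j^2-(w_{j+1}-w_j)^2)^{1/2}$. The linearisation of (2.4) is the tridiagonal matrix $A$, indexed by $a<i<b$, with
$$A_{ii}=1+\theta_i(\lambda_{i-1}^{-1}+\lambda_i^{-1}),\qquad A_{i,i-1}=-\theta_i\lambda_{i-1}^{-1},\qquad A_{i,i+1}=-\theta_i\lambda_i^{-1}.$$
Let $D_i^-$ and $D_i^+$ be its pivots under elimination from the left and from the right:
$$D_i^\pm=A_{ii}-A_{i,i\pm1}A_{i\pm1,i}/D^\pm_{i\pm1}.$$
The last term is absent at the first step. Then $D_i^\pm=1+O(\Lambda^{-1})$, and $\det A=\prod D_i^-=\prod D_i^+$. Define
$$F_i=|\theta_i|e^{G_i},\qquad G_i=\tfrac12\log\frac{L_{i-1}L_i}{\lambda_{i-1}\lambda_iD_i^-D_i^+}\qquad(a<i<b).$$
At the ends, put $F_a=e^{G_a}=(L_a/\lambda_a)^{1/2}$ and $F_b=e^{G_b}=(L_{b-1}/\lambda_{b-1})^{1/2}$. These definitions are symmetric under time reversal.

**Lemma 2.2.** *On the orbits with a given itinerary on $[a,b]$,*
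$$d\mu=\prod_{a\le j<b}\frac{V_j}{L_j}\prod_{a\le i\le b}F_i\;dw_a\,dw_b.$$

*Proof.* By (2.1), $d\mu=\lambda_a^{-1}dw_a\,dw_{a+1}$. By Cramer's rule,
$$|\partial w_{a+1}/\partial w_b|=(\det A)^{-1}\prod_{a<i<b}|\theta_i|/\lambda_i.$$
Multiplying the two expressions gives the formula. ∎

Fix an even integer $M$ with $\delta=2\pi/M\in[\Lambda^{-1/2},2\Lambda^{-1/2}]$. The *sector* of a real angle $\alpha$ is $\lfloor\alpha/\delta\rfloor$. A *word* on $[a,b]$ is an itinerary on $[a,b]$ together with the sectors of $\alpha_{a-1}$ and $\alpha_b$.

Two formal orbits *agree on* $[a,b]$ if they have the same itinerary there and, at each end of $[a,b]$, one of the following holds:

- both continue with edges in the same sector;
- both stop there with the same boundary value.

**Lemma 2.3.** *If two formal orbits agree on $[a,b]$, then for $a\le i\le b$ their values of $w_i$, $\psi_i$ and $G_i$ differ by at most $CE_i$, where*
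$$E_i=\Lambda^{-(i-a+1)/2}+\Lambda^{-(b-i+1)/2}.$$
*The term belonging to an end at which both orbits stop may be omitted.*

*Proof.* Write $\Delta$ for differences. At an end where both orbits continue, we have $|\Delta\psi|\le2\delta+C/\Lambda$ and $|\Delta D^\pm|+|\Delta G|\le C/\Lambda$. At an end where both stop, $\Delta w=0$.

At interior points, (2.4) gives
$$|\Delta w_i|+|\Delta\psi_i|\le C\Lambda^{-1}(|\Delta w_{i-1}|+|\Delta w_{i+1}|).$$
Since $E_{i\pm1}\le\Lambda^{1/2}E_i$, the ratio $|\Delta w_i|/E_i$ cannot attain a positive maximum in the interior. This proves the bounds for $w_i$ and $\psi_i$.

The recursion for the pivots now gives $|\Delta D_i^\pm|\le CE_i+C\Lambda^{-2}|\Delta D^\pm_{i\pm1}|$. Hence $|\Delta D_i^\pm|\le CE_i$, and the bound for $G_i$ follows. ∎

## 3. Bounding the probability of grazing collisions and near misses

### 3.1. A single beam

A *beam* of width $\beta\le\pi/2$ is a family of rays leaving one scatterer. The rays are indexed by their direction $\varphi$ in an open interval $B$ of length $\beta$. Their impact parameter $w(\varphi)$ is $C^1$ and satisfies $|dw/d\varphi|\le\sqrt\Lambda$.

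The directions whose rays meet a given disc, at centre distance $s$ from the source, form an interval. We call it the *shadow* of the disc. By (2.1), the impact parameter at that disc has derivative in $[s/2,2s]$ whenever $\varphi$ is within $1/2$ of the direction of the disc. A ray meets discs in order of centre distance.

Suppose that the ray $\varphi$ first hits a target at centre distance $L$, with impact parameter $w'$. We use the following notation.

- $h'=1-|w'|$.
- $J$ is the connected component containing $\varphi$ of the set of directions with this target.
- $u=L\operatorname{dist}(\varphi,\partial J)$.
- $c^-$ and $c^+$ are the least clearances among obstacles within distance $3L/4$ of the source and of the target, respectively. The minimum of the empty set is $\infty$.

Every obstacle is counted in $c^-$ or in $c^+$.

**Lemma 3.1.** *There is a function $X\ge1$ on $B$ with $|\{X>t\}|\le C\beta t^{-1/3}$ such that, for almost every ray with a target,*
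$$Xc^-\ge\min(1,\beta),\qquad Xu\ge\min(h',\beta\sqrt L),\qquad Xu\ge\min(1,\beta\sqrt L,c^+).\tag{3.1}$$

*Proof.* Remove the shadows from $B$ in order of distance. The number of remaining components increases only when a shadow lies in the interior of a component, and then it increases by one. Call such a disc a *splitter*. The shadows of splitters are disjoint, and each has length at least $1/s$. Therefore
$$\sum_{\text{splitters}}1/s\le\beta.\tag{3.2}$$

We construct three functions, each satisfying $|\{X_i>t\}|\le C\beta/t$.

Let $s_k=\Lambda(4/3)^k$ for $k\ge0$, and put $b_k=\min(\beta s_k^{-1/2},s_k^{-1})$. Let $O_k\subset B$ be what remains after removing the shadows of all discs at distance less than $s_k$. If $O_k$ has $N_k$ components, then (3.2) gives $\sum_kN_kb_k\le C\beta$. So we may take
$$X_1=\max\Bigl(1,\ \max_{k:\,s_k\le L}\frac{b_k}{\operatorname{dist}(\varphi,\partial O_k)}\Bigr).$$

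Next take $X_2=|J|/\operatorname{dist}(\varphi,\partial J)$.

Finally, call $J$ *closing* if neither endpoint is tangent to the target. Such a $J$ is an entire component that disappears when the target's shadow is removed. The $k$th closing interval, for $k\ge2$, therefore occurs after the $(k-1)$st splitter. By (3.2),
$$\sum_{\text{closing }J}\min(\beta,1/L)\le2\beta.$$
So we may take $X_3=\max(1,\min(\beta,1/L)/|J|)$ on closing intervals, and $X_3=1$ elsewhere.

Put $X=CX_1X_2X_3$. This has the required tail, and we now verify (3.1).

For an obstacle at distance $s\le3L/4$, choose $k$ with $s<s_k\le4s/3$. All directions within $b_k/X_1$ of $\varphi$ lie in $B$ and miss this obstacle. Its clearance is thus at least $sb_k/(2X_1)$. This proves the first inequality.

If $J$ is closing, then $u\ge\min(1,\beta L)/(X_2X_3)$, and the other two inequalities follow.

Otherwise one endpoint of $J$ is tangent to the target. Then $|J|\ge h'/(2L)$, which gives the second inequality. For the third, let $k$ be maximal with $s_k\le L$. There are three possibilities for the other endpoint.

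- It is also tangent to the target. Then $|J|\ge1/L$.
- It lies outside $O_k$. Then $|J|\ge b_k/X_1$.
- It is tangent to an obstacle at distance greater than $3L/4$. Then $|J|\ge c^+/(2L)$.

Since $u=L|J|/X_2$, the third inequality holds in each case. ∎

### 3.2. Iteration

Fix $\mathcal P$, $p_0$ and $w_0$. Divide the circle of directions $\varphi_0$ into four equal arcs. These are the *pieces* of generation $0$, and each is a beam.

Given a piece of generation $j$, decompose its beam into the intervals $J$ above, and parametrise each $J$ by $w_{j+1}$. Partition $J$ into intervals $I$ with
$$\tfrac12\eta\operatorname{dist}(I,\partial J)\le|I|\le\eta\operatorname{dist}(I,\partial J),$$
where $\eta=\eta(\Theta)$ is small. These are the pieces of generation $j+1$.

On such a piece we have $|I|\le\eta h_{j+1}$, and
$$\Bigl|\frac{d\log|\Theta'|}{dw}\Bigr|\le\frac C{h_{j+1}},\qquad\frac{d\varphi_{j+1}}{dw_{j+1}}=\frac1{\theta_{j+1}}+O(\Lambda^{-1}).\tag{3.3}$$
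The outgoing rays therefore again form a beam. Its width satisfies $\beta_{j+1}\asymp|I|/\sqrt{h_{j+1}}$.

**Lemma 3.2.** *Under $\mu$, conditionally on a piece of generation $j$, the direction $\varphi_j$ has density at most $C/\beta_j$.*

*Proof.* Let $0<i<j$. By (3.3), the derivative of $w_i\mapsto w_{i+1}$ varies by a factor of at most $2$ on each interval $J$. Each piece occupies a fraction at most $\eta$ of its $J$. Hence the given piece occupies a fraction at most $2^{-(j-i)}$ of its ancestor of generation $i$.

By (3.3), $\log|\theta_i|$ therefore varies by at most $C2^{-(j-i)}$ on the given piece. By Lemma 2.3, applied on $[0,j-1]$, the variation of $\sum_iG_i$ is bounded too. Lemma 2.2 now shows that the density in $w_j$ is constant up to a bounded factor. By (3.3), the same holds in $\varphi_j$. ∎

The function $X$ of Lemma 3.1 varies by a bounded factor on each piece of the next generation. Let $x_j$ be the logarithm of its supremum on the piece of generation $j+1$, plus a sufficiently large constant. Then
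$$\mathbb E\bigl(e^{x_j/4}\mid\text{piece of generation }j\bigr)\le C.\tag{3.4}$$

Put $f_j=-\log\beta_j$ and $H_j=-\log h_j$. We have $h_{j+1}\ge u/2$ and $\beta_{j+1}\ge cu/\sqrt{h_{j+1}}$. So for any $0\le\gamma_j\le\frac12\log L_j$, (3.1) gives
$$\begin{aligned}-\log c_j^-&\le\max(0,f_j)+x_j,\\ f_{j+1}&\le\max(\tfrac12H_{j+1},\,f_j-\gamma_j)+x_j,\\ H_{j+1}&\le\max(0,\,f_j-\gamma_j,\,-\log c_j^+)+x_j.\end{aligned}\tag{3.5}$$

Now fix $n$, and run the same construction backwards in time from collision $n$. Let $\tilde\beta_j$ be the width of the backward beam at collision $j$, and put $g_j=-\log\tilde\beta_j$. Let $y_j$ be the analogue of $x_j$ for flight $j$. These quantities satisfy the time reversals of (3.4) and (3.5). In particular, by Cauchy–Schwarz,
$$\int\exp\Bigl(\tfrac18\sum_{j<n}(x_j+y_j)\Bigr)d\nu\le C^n.\tag{3.6}$$

### 3.3. Combining the two directions of time

The inequalities (3.5) do not close, since they give no bound on $c_j^+$. The backward beams supply this bound. The factor $\frac12$ in (3.5) then makes the combined system a contraction.

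**Proposition 3.3.** *For $0\le j<n$, let $v_j\ge x_j+y_j$ and $0\le\gamma_j\le\frac12\log L_j$. There are numbers $Q_j\ge v_j$ with the following properties.*

1. *$\min(m_j,\beta_j,\tilde\beta_{j+1})\ge e^{-Q_j}$.*
2. *For $t>0$, at most $24t^{-1}\sum_iv_i$ indices $j$ satisfy both $Q_j>3t$ and $\gamma_j\ge t$.*
3. *If all $\gamma_j$ equal $\gamma$, then $|Q_{j+1}-Q_j|\le\gamma$.*

*For $n=1$ we may take $Q_0=8v_0$.*

*Proof.* Put $R_0=R_n'=0$, and define
$$R_{j+1}=(R_j-\gamma_j)_++8v_j,\qquad R_j'=(R_{j+1}'-\gamma_j)_++8v_j,\qquad Q_j=R_j+8v_j+R'_{j+1}.$$
Property 3 is immediate. Telescoping shows that $\sum_j\min(R_j,\gamma_j)$ and $\sum_j\min(R'_{j+1},\gamma_j)$ are each at most $8\sum v_j$. This proves property 2.

For property 1, combine the last line of (3.5) with the time reversal of the first line. This gives
$$H_{j+1}\le\max(0,\,f_j-\gamma_j,\,g_{j+1})+v_j.\tag{3.7}$$
Define
$$\bar f_j=\tfrac34R_j+\tfrac12R_j',\qquad\bar g_j=\tfrac12R_j+\tfrac34R_j',\qquad\bar H_j=R_j+R_j'.$$
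We have $R_{j+1}\ge8v_j$, $R_{j+1}\ge R_j-\gamma_j+8v_j$ and $R_j'\le R'_{j+1}+8v_j$. It follows that
$$\bar f_{j+1}\ge\max(\tfrac12\bar H_{j+1},\,\bar f_j-\gamma_j)+v_j,\qquad\bar H_{j+1}\ge\max(\bar f_{j+1},\,\bar g_{j+1}+v_j).$$

Let $\Omega=\max_{0\le j\le n}(H_j-\bar H_j)_+$. Since $f_0\le0$, induction in (3.5) gives $f_j\le\bar f_j+\Omega/2$ for all $j$. By symmetry, $g_j\le\bar g_j+\Omega/2$.

Now (3.7) and its time reversal give $H_j\le\bar H_j+\Omega/2$ for all $j$. Hence $\Omega=0$.

The first line of (3.5) and its time reversal then give $-\log c_j^-\le\bar H_j$ and $-\log c_j^+\le\bar H_{j+1}$. Both $\bar H_j$ and $\bar H_{j+1}$ are at most $Q_j$, so property 1 follows. ∎

Take $n=1$ and use (3.4) in both directions. For any finite $\mathcal A\subset\mathcal P$, this yields
$$\mu\bigl(p_0,p_1\in\mathcal A,\ m_0<e^{-t}\bigr)\le C\,\#\mathcal A\,e^{-t/64},\qquad\nu(m_0<e^{-t})\le Ce^{-t/64}.\tag{3.8}$$

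### 3.4. Long flights do not cluster

Call flight $j$ an *$L$-flight* if $L\le L_j<2L$.

**Proposition 3.4.** *For every $A>0$ there are $K$ and $C'$, depending also on $\Lambda$, with the following property. For all $L\ge2$, the $\nu$-probability that more than $K$ of the first $n=\lceil A\log L\rceil$ flights are $L$-flights is at most $C'L^{-10}$.*

*Proof.* We may assume that $L$ is large. Put $\varepsilon=1/20$. Call an edge of length in $[L,2L)$ *open* if the flights along it have measure at least $L^{-1-3\varepsilon}$. By (2.2), every $L$-flight with margin at least $L^{-\varepsilon}$ runs along an open edge.

By Lemma 2.1, at most $C_\Lambda L^{1+3\varepsilon}$ open edges start within distance $2L$ of any given point. Call a centre *rich* if more than $L^{2/3}$ open edges start there. Then at most $L^{2/3}$ rich centres lie within distance $2L$ of any point.

Say that an open edge is *rare at* its endpoint $p$ if $p$ is not rich, or if the other endpoint is rich. Every open edge is rare at one of its endpoints. At most $L^{2/3}$ edges starting at any centre are rare there.

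Each target at distance at least $L$ has a shadow of length at most $4/L$. Suppose that $\beta_j\ge L^{-\varepsilon}$. By Lemma 3.2, the conditional probability that flight $j$ uses an open edge that is rare at its source is at most $CL^{-1/3+\varepsilon}\le L^{-1/4}$. The probability that this happens for $44$ indices $j<n$ is thus at most $n^{44}L^{-11}$. The same holds backwards in time, for edges that are rare at their target.

Now apply Proposition 3.3 with $v_j=x_j+y_j$ and $\gamma_j=\frac12\log L_j$. By (3.6), there is $K_1$ such that $\sum v_j\le K_1\log L$ outside a set of measure $L^{-10}$. In that case at most $72K_1/\varepsilon$ of the $L$-flights have $Q_j>\varepsilon\log L$. All other $L$-flights are of one of the two kinds just counted. ∎

## 4. Regeneration

### 4.1. Marks and cuts

We call the quantities $F_i$ and $V_j$ in Lemma 2.2 *factors*. For an integer $r\ge0$, the *window of level $r$* of $F_i$ is $[i-r,i+r]$, and that of $V_j$ is $[j-r,j+1+r]$.

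For a factor $\Phi$, let $\Phi^{(r)}$ be its infimum over all formal orbits that agree with the given orbit on this window. Put $\Phi^{(-1)}=0$. The number $\Phi^{(r)}$ depends only on $\mathcal P$ and the word in the window, and it is nondecreasing in $r$.

On a two-sided infinite orbit we set $\Phi=\lim_r\Phi^{(r)}$. By Lemma 2.3, this is almost surely the limit of the values of $\Phi$ on long finite segments of the orbit.

Given the orbit, attach to the factors independent *marks* $r_\Phi$ with
$$\mathbb P(r_\Phi\le r)=\Phi^{(r)}/\Phi.$$
The mark of $V_j$ is then deterministic. We realise the mark of $F_i$ as the least $r$ with $1-F_i^{(r)}/F_i<e^{-\zeta_i}$, where the $\zeta_i$ are independent standard exponential variables. We also attach an independent fair coin to each collision.

We keep the names $\mu$ and $\nu$ for the extended measures. The law of the marked orbit remains invariant under the shift and under time reversal.

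A word on a one-point interval is a *state*. It is a triple $(p,k,k')$ of a centre, an incoming sector and an outgoing sector, modulo adding $M$ to both sectors. We distinguish two kinds of states.

- A state is *regular* if $\delta(k'-k)\in[\Lambda^{-1/4},2\pi-\Lambda^{-1/4}]$. For such a state, $F^{(0)}\ge c\Lambda^{-1/4}$.
- A state is *symmetric* if $k'=k+M/2$. Such a state is its own time reversal, and has $F^{(0)}\ge c$.

We call collision $i$ a *cut* if its state is regular and no factor $\Phi$ has $i$ in the interior of its window of level $r_\Phi$.

Put $\xi_j=\zeta_j-\log m_j$ and $d(i,j)=\operatorname{dist}(i,\{j,j+1\})$. By (3.8),
$$\nu(\xi_j>t)\le Ce^{-t/128}.\tag{4.1}$$

**Lemma 4.1.** *If $\xi_j\le(r+1)\ell/4$, then the marks of $F_j$ and $V_j$ are at most $r$. Consequently $i$ is a cut if $\xi_j\le(1+d(i,j))\ell/4$ for all $j$.*

*Proof.* By Lemma 2.3, we have $1-F_j^{(r)}/F_j\le C\Lambda^{-(r+1)/2}/m_j$. By Lemma 2.3 and (2.2), we have $V_j^{(r)}=1$ once $m_j>C\Lambda^{-(r+1)/2}$. This gives the first assertion. For the second, note also that $h_i\ge\Lambda^{-1/4}$ implies that the state at $i$ is regular. ∎

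### 4.2. The Markov property

Define the *weight* of a word $Z$ on $[0,n]$ by
$$W(Z)=\bigl(F_0^{(0)}F_n^{(0)}\bigr)^{1/2}\prod_{0<i<n}F_i^{(0)}\prod_{0\le j<n}\frac{V_j^{(0)}}{L_j}.$$
It is invariant under time reversal, and multiplicative when words are joined at a common state.

**Proposition 4.2.** *For almost every $\mathcal P$, the following holds for every state $\sigma$ at which cuts have positive measure. Condition on $0$ being a cut with state $\sigma$.*

1. *The marked itineraries before and after $0$ are independent.*
2. *Let $Z$ be a word on $[0,n]$ from $\sigma$ to $\sigma$. With probability $W(Z)$, the orbit follows $Z$, all factors in $[0,n]$ have mark $0$, and $n$ is a cut.*

*Proof.* First work on a finite interval $[-N,n+N]$. Define marks as before, with the same $\zeta_i$, but use the factors of this finite segment and intersect all windows with the interval. By Lemma 2.2, the joint density of itinerary, boundary values and marks is
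$$\prod_jL_j^{-1}\prod_\Phi\bigl(\Phi^{(r_\Phi)}-\Phi^{(r_\Phi-1)}\bigr).$$
Each term of the second product depends only on the data in its window.

If $0$ is a cut with state $\sigma$, every window lies on one side of $0$. The density then splits as a function of the left part, times $F^{(0)}(\sigma)$, times a function of the right part. Any left part ending in $\sigma$ can be joined to any right part starting in $\sigma$. This proves assertion 1 on the finite interval.

Inserting $Z$ with zero marks at the cut multiplies the density by exactly $W(Z)$. Comparing the intervals $[-N,N]$ and $[-N,n+N]$ gives the finite version of assertion 2.

Now let $N\to\infty$. By (4.1), we have $\xi_j=o(|j|)$ almost surely. Lemma 4.1 applies equally to the finite segments. So all but finitely many factors have windows that avoid $[0,n]$, uniformly in $N$. Each remaining mark almost surely equals its value on the infinite orbit once $N$ is large.

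The events in question lie in the set of finite measure where $p_0$ is the centre of $\sigma$. Dominated convergence therefore proves both assertions for events that involve finitely many symbols and marks, and this suffices. ∎

Given a cut at $0$, the later cuts are determined by the marked future, and the earlier cuts by the marked past. The states at successive cuts thus form a Markov chain.

### 4.3. Gates

**Lemma 4.3.**

1. *From every centre there is a clear edge of length at most $C\Lambda^{3/2}$ in any prescribed sector.*
2. *Any two regular states at distance at most $r$ are joined by a word with at most $C_{r,\Lambda}$ flights and weight at least $c_{r,\Lambda}$.*

*Proof.* By [D2], the middle third of the sector contains a centre within distance $C\Lambda/\delta$. While the edge to it has an obstacle, replace its endpoint by that obstacle. Each replacement shortens the edge by at least $\Lambda/2$, and turns it by at most $5/s$, where $s$ is the new length. The total change of direction is at most $C\ell/\Lambda<\delta/3$. This proves assertion 1.

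An obstacle divides an edge into two edges, each shorter by at least $\Lambda/2$. By induction, any two centres are therefore joined by a chain of clear edges, whose number and lengths are bounded in terms of the distance.

For assertion 2, choose the first and last edges by assertion 1, and connect them by such a chain. The direction may change by less than $\pi/4$ at some intermediate centres. At each of these, insert a trip out and back along a clear edge that is almost perpendicular to the incoming direction. All states are now regular, and all $V_j^{(0)}$ equal $1$. ∎

Let $p(z)$ be the lexicographically first centre in $\square_z$. The symmetric state $\sigma_z=(p(z),0,M/2)$ is the *gate* at $z$. A *renewal* is a cut whose state is a gate and whose coin shows heads.

**Proposition 4.4.** *The $\nu$-probability that $[0,n]$ contains no renewal is at most $C_\Lambda e^{-c_\Lambda n}$.*

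*Proof.* Apply Proposition 3.3 with $v_j=x_j+y_j+\zeta_j$ and $\gamma_j=\ell/16$. By (3.6), we have $\sum v_j\le Cn$ outside a set of measure $e^{-n}$. Taking $t=\ell/48$ in property 2, we then have $Q_i\le\ell/16$ for all but $Cn/\ell\le n/20$ indices.

For such an $i$ and any $0\le j<n$,
$$\xi_j\le2Q_j\le2Q_i+|i-j|\ell/8\le(1+d(i,j))\ell/4.$$
By (4.1), outside a set of measure $Ce^{-cn}$, the same bound holds for all $j\notin[0,n)$ and all $i\in[n/3,2n/3]$. For large $n$, Lemma 4.1 therefore gives at least $n/4$ cuts in $[0,n]$.

By Lemma 4.3, every regular state lies on a loop that passes through a gate, has at most $n_0=C_\Lambda$ flights, and has weight at least $c_\Lambda$. By Proposition 4.2, after any cut there is a renewal among the next $n_0$ cuts with conditional probability at least $c_\Lambda/2$. Applying this at every $n_0$th cut proves the claim. ∎

### 4.4. The conductances

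Let $\omega(z,z')$ be the $\mu$-measure of the marked orbits that have a renewal at gate $z$ at collision $0$, and the next renewal at gate $z'$. Put $\omega(z)=\sum_{z'}\omega(z,z')\le4\pi$.

The gates are symmetric states. Invariance under the shift and under time reversal therefore gives
$$\omega(z,z')=\omega(z',z).$$
The family $\omega$ is stationary and ergodic under $\mathbb Z^2$. By Proposition 4.2, the gates of successive renewals form a Markov chain $(Z_k)$ on $\mathbb Z^2$, with transition probabilities $\omega(z,z')/\omega(z)$.

For neighbouring sites $z,z'$, take a loop from $\sigma_z$ through $\sigma_{z'}$ by Lemma 4.3, and prescribe its coins. This shows that
$$\omega(z,z')\ge c_\Lambda\,\omega(z)\qquad(|z-z'|=1).\tag{4.2}$$

**Proposition 4.5.** *Almost surely $\omega(0)>0$, and $\mathbb E\,\omega(0)^{-1}<\infty$.*

*Proof.* Let $\mathcal B_N$ be the event that $\xi_j>(1+d(0,j))\ell/4$ for some $j$ with $d(0,j)\ge N$. By (4.1), there is an absolute constant $\varepsilon>0$ with
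$$\nu(\mathcal B_N)\le C\Lambda^{-8\varepsilon N}.$$
We construct a family of words whose total weight decays much more slowly than this. Fix $n=\lceil32/\varepsilon\rceil$.

*Step 1. There are symmetric states $\sigma,\sigma'$, within distance $C_\Lambda$ of the origin, such that the words from $\sigma$ to $\sigma'$ with $n+2$ flights have total weight at least $\Lambda^{-\varepsilon n}$.*

The orbits with $|p_0|\le\Lambda^3$ have measure at least $c\Lambda^4$. We discard two subsets.

First discard those for which one of the first $n$ flights has $L_j>\Lambda^3$. The first such flight starts in $B(0,(n+1)\Lambda^3)$. The initial parts of distinct flights sweep out disjoint subsets of phase space, with volume element $d\mu\,dt$. So long flights starting in this disc have measure at most $Cn^2\Lambda^6/\Lambda^3$. By invariance of $\mu$, we have discarded measure at most $Cn^3\Lambda^3$.

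Next discard those with $m_j<\Lambda^{-1/4}$ for some $j<n$. By (3.8), this removes measure at most $Cn^3\Lambda^{4-1/256}$.

What remains has measure at least $1$. Let $Z$ be the word on $[0,n]$ of a remaining orbit. Its states are regular. By Lemma 2.3, it has $V_j^{(0)}=1$ for all $j$, and $F_i\le2F_i^{(0)}$ at interior collisions. By Lemma 2.2, the orbits with this word have measure at most $2^{n+4}\Lambda W(Z)$.

Extend $Z$ at each end by a clear edge in the prescribed sector, ending in a symmetric state. By Lemma 4.3, each extension multiplies the weight by at least $\Lambda^{-2}$. There are at most $\Lambda^{10}$ possible pairs of end states. Some pair therefore carries weight at least $2^{-n}\Lambda^{-16}\ge\Lambda^{-\varepsilon n}$.

*Step 2.* Fix $k\ge1$. Join $\sigma_0$ to $\sigma$ by Lemma 4.3, and then pass $k$ times between $\sigma$ and $\sigma'$, using the words of Step 1 and their reversals. This gives words from $\sigma_0$ with a common number $N\ge kn$ of flights. Their total weight is at least $c_\Lambda\Lambda^{-\varepsilon kn}$.

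Join the reversal of one of these words to another, obtaining a word $Z$ on $[-N,N]$. We claim that the orbits that follow $Z$, with all marks in $[-N,N]$ equal to zero, have measure at least $c_\Lambda W(Z)$.

To see this, extend $Z$ by a clear edge at each end and apply Lemma 2.2. Given the orbit, the marks vanish with probability $\prod_{|i|\le N}F_i^{(0)}/F_i$, where $F_i$ refers to the infinite orbit. By Lemma 2.3, the product of these $F_i$ agrees up to a bounded factor with the corresponding product for the finite segment. The claim follows.

For such an orbit, $0$ is a cut unless $\mathcal B_{kn}$ occurs. Hence
$$\omega(0)\ge c_\Lambda\Lambda^{-2\varepsilon kn}-\mu\bigl(\mathcal B_{kn}\cap\{p_0\in\square_0\}\bigr).$$
Markov's inequality now gives
$$\mathbb P\bigl(\omega(0)<\tfrac12c_\Lambda\Lambda^{-2\varepsilon kn}\bigr)\le C_\Lambda\Lambda^{-6\varepsilon kn}$$
for all $k$. This proves the proposition. ∎

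## 5. Convergence to Brownian motion

### 5.1. The length of an excursion

Let $\mathcal R$ be the event that collision $0$ is a renewal. On $\mathcal R$, let $N$ be the number of flights until the next renewal, and put $Y=\sum_{j<N}L_j$. The duration of this *excursion* lies between $Y/2$ and $2Y$. Its diameter and $|Z_1-Z_0|$ are at most $2Y$.

**Proposition 5.1.** *For every $u\in[1,\infty]$,*
$$\int_{\mathcal R}\min(Y,u)^2\,d\nu\le C_\Lambda\int\min(L_0,u)^2\,d\nu.$$

*Proof.* For $L$ a power of $2$, let $N_L$ be the number of $L$-flights in the excursion. Put $U=\max_LLN_L^2$. Then
$$Y\le\sum_{L\le U}2L(U/L)^{1/2}\le CU.$$
Hence $\min(Y,u)^2\le C\sum_L\min(L,u)^2N_L^4$.

By Proposition 4.4, $N$ has an exponential tail. Together with Proposition 3.4, this gives $K$ such that $\nu(\mathcal R\cap\{N_L>K\})\le C_\Lambda L^{-10}$ for all $L$. By Kac's formula, $\int_{\mathcal R}N_L\,d\nu=\nu(L\le L_0<2L)$. Cauchy–Schwarz therefore gives
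$$\int_{\mathcal R}N_L^4\,d\nu\le K^3\nu(L\le L_0<2L)+C_\Lambda L^{-5}.$$
Summing over $L$ completes the proof. ∎

### 5.2. The random walk

Under $\nu(\,\cdot\mid\mathcal R)$, the configuration seen from $Z_k$ is a stationary reversible Markov chain. By (4.2) and Proposition 4.5, the walk is irreducible. The chain is therefore ergodic; see [Bi, §2]. The sequence of marked excursions is ergodic as well, since the excursions are independent given the walk.

Let $g(z,z')$ be a translation covariant, antisymmetric, square integrable function of a step. Put $g_k=g(Z_k,Z_{k+1})$, and let $b(z)$ be the mean of $g$ over a step from $z$. We use the forward–backward decomposition of Lyons and Zheng [LZ]:
$$2\sum_{k<n}g_k=\sum_{k<n}\bigl(g_k-b(Z_k)\bigr)+\sum_{k<n}\bigl(g_k+b(Z_{k+1})\bigr)+b(Z_0)-b(Z_n).\tag{5.1}$$
The first sum on the right is a martingale. The second consists of martingale differences in reversed time.

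The next statement is proved in [Bi, §4] for nearest neighbour walks, following [BB]. Long jumps are treated in [BCKW] under stronger moment conditions. We include a proof.

**Proposition 5.2.** *Assume* [D3]. *For almost every $\mathcal P$ and every starting site, $n^{-1/2}Z_{\lfloor nt\rfloor}$ converges in distribution to a Brownian motion with deterministic positive definite covariance.*

*Proof.* By Proposition 5.1, $\mathbb E\sum_z\omega(0,z)|z|^2<\infty$. By (4.2) and Proposition 4.5, $\mathbb E\,\omega(0,e_i)^{-1}<\infty$ for the unit vectors $e_1,e_2$.

We use the standard corrector [Bi, §3]. It is obtained by projecting $-z$ onto the closure of the gradients of stationary functions, in the norm $(\mathbb E\sum_z\omega(0,z)|\cdot|^2)^{1/2}$. This gives a function $\chi:\mathbb Z^2\to\mathbb R^2$ with stationary increments and $\chi(0)=0$, such that $\Psi(z)=z+\chi(z)$ is harmonic for the walk.

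By Cauchy–Schwarz, $\chi(e_i)$ is an $L^1$ limit of coboundaries for the shift by $e_i$. Hence $\mathbb E\chi(e_i)=0$, and almost surely $\chi(te_i)=o(|t|)$.

For almost every $\mathcal P$, the martingale $\Psi(Z_k)$ satisfies the invariance principle, by the ergodic theorem and the Lindeberg–Feller theorem. Its covariance is positive definite, because $\mathbb E\Psi(e_i)=e_i$. It remains to show that $\max_{k\le n}|\chi(Z_k)|=o(\sqrt n)$ in probability.

Fix $\varepsilon\in(0,1/4)$. Call $z$ *good* if
$$|\chi(z+te_i)-\chi(z)|\le K+\varepsilon|t|\qquad\text{for all }t\in\mathbb Z,\ i=1,2.$$
Choose $K$ so that this has positive probability. The vertical line through a good site meets the horizontal axis. Hence, for all good $z$,
$$|\chi(z)|\le K'(\mathcal P)+2\varepsilon|z|.$$

Apply (5.1) to the increments of $\chi$, between two successive visits to good sites. These visits are stopping times in both directions. By Doob's inequality and Kac's formula, the maximum of each martingale between two visits has finite second moment. So does the maximum of $|b|$.

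The oscillation of $\chi$ between successive visits is thus square integrable. By the ergodic theorem, the largest of the first $n$ oscillations is almost surely $o(\sqrt n)$. Therefore
$$\max_{k\le n}|\chi(Z_k)|\le o(\sqrt n)+2\varepsilon\max_{k\le n}|Z_k|.$$
Since $Z_k=\Psi(Z_k)-\chi(Z_k)$, the left side is at most $o(\sqrt n)+4\varepsilon\max_{k\le n}|\Psi(Z_k)|$. As $\varepsilon$ is arbitrary, the proof is complete. ∎

### 5.3. Proofs of the main theorems

We have worked under [S] throughout, so the following arguments also prove Theorem 1.3.

*Proof of Theorem 1.1.* Let $\mu_z$ be $\mu$ conditioned on a renewal at gate $z$ at collision $0$. Let $t_k$ be the time of the $k$th renewal.

By Proposition 5.1 and the ergodic theorem, $t_k/k$ converges almost surely to a deterministic limit in $(0,\infty)$. For the same reason, the largest diameter of the first $k$ excursions is almost surely $o(\sqrt k)$.

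Now start from an absolutely continuous initial distribution and wait for the first renewal. The initial segment is negligible in the limit. The marked orbit seen from that renewal has a law absolutely continuous with respect to $\sum_z\mu_z$. The two almost sure statements above therefore remain valid. It suffices to prove the invariance principle for $(Z_k)$ under each probability measure of the form $f\mu_z$.

By Lemma 2.3, the itinerary determines the orbit. So $f$ can be approximated in $L^1$ by densities that depend only on the marked past and on finitely many excursions. For such a density, Proposition 4.2 shows that the subsequent walk is a mixture of walks started at fixed sites. Proposition 5.2 applies to each of them, with the same limit. ∎

*Proof of Theorem 1.2.* Tightness is preserved under an absolutely continuous change of measure. We may thus work under $\nu(\,\cdot\mid\mathcal R)$.

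At most $n$ excursions are completed by time $n$. Put $u=A\sqrt{n\log n}$, with $A\ge2$ and $n\ge2$. By (2.3) and Proposition 5.1,
$$\mathbb E\min(Y,u)^2\le C_\Lambda\log u.$$
The probability that one of the first $n+1$ excursions has $2Y>u$ is therefore at most $C_\Lambda nu^{-2}\log u$.

Apply (5.1) and Doob's inequality to $g(z,z')=(z'-z)1_{\{|z'-z|\le u\}}$. The probability that one of the first $n$ partial sums exceeds $u$ in norm satisfies the same bound. This bound tends to zero as $A\to\infty$, uniformly in $n$. ∎

## 6. Examples and open questions

### 6.1. Examples

Take the triangular lattice with unit spacing. Displace each point independently and uniformly within a disc of radius $0.45$, and apply a uniform random translation to the whole set. Then [D1–2] hold.

Discs of radius $0.44>\sqrt3/4$ centred on the lattice have finite horizon. A long segment of length $L$ therefore meets at least $cL$ of them. Each of the corresponding scatterers blocks the segment with probability at least $c\rho$, independently of the others. So the free path has an exponential tail, and [D3] holds for every small $\rho$. The horizon is nevertheless almost surely infinite.

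The equivalent form of [D3] in Section 1.1 is preserved when scatterers are added. Theorem 1.1 therefore also applies to any stationary ergodic Delone set containing this one, however the additional points are correlated.

Theorem 1.2 applies to every ergodic Delone set. This includes the vertex sets of Penrose tilings and the planar regular cut-and-project sets of [MS, §5.3], with any ergodic translation invariant measure on their hulls.

### 6.2. Open questions

By (2.3), the second moment of the free path in a Delone set diverges at most logarithmically. Theorem 1.1 covers all cases in which it converges. When it diverges, we have not determined for which sets a Brownian limit exists, or with which normalisation.

In dimension $d\ge3$, a grazing collision expands a wave front strongly in only one direction. The second line of (3.5) then loses its factor $\frac12$. It would be interesting to combine our two-sided argument with the anisotropic estimates of [CCL].

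Our proof also uses both parts of [D2] and the smallness of $\rho$. In particular, it does not cover Poisson configurations.
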